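\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{fact}[subsection]{Fact}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\F}{{\cal F}}
\newcommand{\I}{{\cal I}}
\newcommand{\HH}{{\cal H}}
\begin{document}

\title{The indices of finite depth subfactors below nine.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

By \cite{J83} the index of a subfactor is either at least $4$ or one of the numbers $4\cos^2(\pi/\ell)$. Every number above $4$ occurs, but only countably many occur for subfactors of finite depth. Call this countable set $\I$. What is known about its shape above $4$ has come mostly from listing subfactors. Haagerup began the list in \cite{Ha}, and the project surveyed in \cite{JMS} and continued in \cite{AMP} has carried it to index $5\frac14$. For $1$-supertransitive subfactors with no intermediate subfactor it reaches $6\frac15$ (\cite{LMP}). Listing cannot go on much longer, since at index $6$ every finite quotient of the modular group gives a finite depth subfactor (\cite{BH}).

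The indices behave much better than the subfactors do. Tensoring the discrete series with the subfactor of index $2$ gives a second series $8\cos^2(\pi/\ell)$ in $\I$. We show that below $9$ there is no third one.

\begin{theorem}\label{main}
Let $c<9$. With finitely many exceptions, every number $\leq c$ which is the index of a finite depth subfactor has the form
$$4\cos^2(\pi/\ell)\qquad\hbox{or}\qquad 8\cos^2(\pi/\ell).$$
The set $\I$ is well ordered and its first three limit points are $4$, $8$ and $9$.
\end{theorem}

The range is optimal, because the indices $(1+2\cos(2\pi/\ell))^2$ of the $SU(3)$ and $SO(3)$ subfactors increase to $9$. Call an irreducible subfactor {\it maximal} if it has no proper intermediate subfactor. The substance of theorem \ref{main} is the following.

\begin{theorem}\label{maximal}
The indices of maximal subfactors of finite depth have no limit point in the open interval $(4,9)$.
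\end{theorem}

The proof uses no classification result above index $4$. It rests instead on the Hilbert modules over the annular category introduced in \cite{J01}. If the index $\delta^2$ has a Galois conjugate $\mu^2$, then the module $V^\mu$ of \cite{J01} sits inside a module over the whole planar algebra. A convergent sequence of distinct indices has conjugates arbitrarily close to its limit, so we obtain modules which are almost trivial. Differentiating them gives a function $\psi$ on the vertices of the principal graphs of a limit planar algebra. For quantum groups at roots of unity $\psi$ is the Casimir operator. In general $\psi$ satisfies strong inequalities, the most useful of which comes from the tensor square of the module. We play these against the first lowest weight vector outside the Temperley--Lieb algebra. Two of the resulting inequalities become equalities at index $9$, one for $SU(3)$ and one for $SO(3)$.

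Several earlier ideas enter. The index of a finite depth subfactor is a cyclotomic integer by \cite{ENO}. This was used to eliminate translates of a fixed graph in \cite{AY} and \cite{CMS}, and spiders in \cite{CG}. The arithmetic of section \ref{arith}, including the well ordering, is of the kind found in \cite{CMS}. Arithmetic alone cannot give theorem \ref{main}: the numbers $3+2\cos(2\pi/\ell)$ are totally positive cyclotomic integers, are largest among their conjugates, and tend to $5$. The description of annular modules by half-braidings and positive multipliers is due to \cite{DGG}, \cite{PV}, \cite{NY1} and \cite{GJ}. Positivity of the tensor square is a form of the Schur product property of \cite{LPW}. Rescaling almost invariant vectors is familiar from the theory of property (T) (\cite{Sh}, \cite{Zu}). The calculations of sections \ref{three} and \ref{two} are in the spirit of \cite{J12} and \cite{BJ}, and inequality (\ref{triple}) is a triple point obstruction related to those of \cite{J12} and \cite{Sn}.

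We argue by compactness, so we obtain neither a list of the exceptions nor a bound on their number.

\section{Notation.}

Let $P$ be an irreducible subfactor planar algebra with modulus $\delta=q+q^{-1}$, $q>1$, and index $s=\delta^2$. Its projections will be called objects, so these are bimodules of the four usual types. We write $X$ for a single string, $X^j$ for $j$ strings with either shading, $\bar Y$ for the conjugate of $Y$ and $d(Y)$ for its dimension. $\Tr$ is the diagrammatic trace and $\tr$ the normalised one. A bar over a trace means the average over the two shadings.

$\F$ is the rotation by one string and $\rho=\F^2$. They preserve the inner product $\Tr(y^*x)$. The Tchebychev polynomials $U_j(x)$ are normalised so that $U_j(\delta)=[j+1]$. Thus
$$[3]=s-1,\qquad [4]=\delta(s-2),\qquad [5]=s^2-3s+1,\qquad [6]=\delta(s-1)(s-3).$$
The Jones--Wenzl projection on $j$ strings is $f_j$. As an object of $P$ it need not be simple.

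We let $n\geq2$ be the least integer with $P_n\neq TL_n$, and $m=\dim P_n-\dim TL_n$. If $P=TL$ we put $n=\infty$. The following facts are standard, see \cite{J01} and \cite{J12}.

\begin{fact}\label{first}
The object $f_j$ is simple for $j<n$. The elements of trace zero in $\End(f_n)$ are killed by all caps and form a space of dimension $m$. Each simple summand of $f_n$ has dimension at least $[n]/\delta$. By Frobenius reciprocity, $f_{n+1}$ contains $f_{n-1}$ with multiplicity $m$.
\end{fact}

\begin{fact}\label{coeff}
If $x\in TL_j$ then $f_j\F^i(x)f_j=af_j$, where $a$ is the coefficient in $x$ of the diagram which $\F^i$ takes to the identity. The coefficient of $E_1$ in $f_2$ is $-1/\delta$. Those of $E_1E_2$ and $E_2E_1$ in $f_3$ are $1/[3]$. That of $E_2E_1E_3E_2$ in $f_4$ is $1/((s-1)(s-2))$.
\end{fact}

We also record a case of the Cauchy--Schwarz inequality.

\begin{fact}\label{variance}
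If $y\in\End(W)$ is self-adjoint with trace zero, and $p\neq0,1$ is a projection in $\End(W)$, then
$$\Tr(y^2)\geq\frac{\Tr(yp)^2}{\Tr p}\cdot\frac{d(W)}{d(W)-\Tr p}.$$
\end{fact}

\section{Galois conjugates of the index.}\label{arith}

\begin{fact}\label{loxton}
Each element of $\I$ is a cyclotomic integer (\cite{ENO}). Its conjugates are positive and no larger than itself, being eigenvalues of $\Gamma\Gamma^t$ for the principal graph $\Gamma$. By Loxton's theorem (\cite{Lo}), a cyclotomic integer whose conjugates have modulus at most $B$ is a sum of at most $L(B)$ roots of unity.
\end{fact}

\begin{lemma}\label{dense}
Let $s_k$ be distinct elements of $\I$ converging to $s$. After passing to a subsequence we have $s_k\leq s$, and there is $s_0<s$ such that every point of $[s_0,s]$ is a limit of conjugates of the $s_k$. In particular $\I$ and its closure are well ordered.
\end{lemma}

Proof. We may suppose $s_k=F(z_k)$, where $F(z)=z^{(1)}+\dots+z^{(L)}$ and $z_k$ is a torsion point of a fixed torus $\mathbb T^L$. By a diagonal argument we may suppose that, for each character $\chi\in\mathbb Z^L$, the root of unity $\chi(z_k)$ is either eventually equal to a constant $c_\chi$ or has order tending to infinity.

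The characters of the first kind form a subgroup $A$, and $\mathbb Z^L/A$ is torsion free. So the set $T$ of points with $\chi(z)=c_\chi$ for all $\chi\in A$ is connected, and it contains $z_k$ for large $k$. It also contains the conjugates of $z_k$ over the number field generated by the $c_\chi$. Over a fixed number field, the average of the conjugates of a root of unity tends to zero as its order tends to infinity. By Weyl's criterion the conjugates of $z_k$ are therefore equidistributed in $T$.

Hence $F$ is real on $T$. It is not constant, so $F(T)$ is an interval $[s_0,s_1]$ in which the conjugates of $s_k$ become dense. Since $s_k$ lies in this interval and is largest among its conjugates, $s=s_1$.

It follows that $\I$ contains no strictly decreasing sequence, and so neither does its closure. $\square$

\section{The Hilbert module of a Galois conjugate.}

In this section $P$ has finite depth and $\sigma$ is an automorphism of $\mathbb C$. For a simple object $Y$ put
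$$\varphi(Y)=\pm\,\sigma(d(Y))/d(Y).$$
The sign is $+$ on even objects. On odd objects it is constant and chosen so that $\varphi(X)>0$. The function $\varphi$ is real, since $d(Y)^2$ is an eigenvalue of a positive semidefinite integer matrix.

For any object $W$, let $\varphi_W\in\End(W)$ act by $\varphi(Y)$ on the $Y$-isotypic part. Inside $\End(X^j)$ we write $\varphi_{[a,b]}$ for this operator placed on the strings $a,\dots,b$. It is $1$ if $a>b$. For $j\geq2$ put
$$T_j=-\varphi_{[1,j]}+\varphi_{[1,j-1]}+\varphi_{[2,j]}-\varphi_{[2,j-1]},\qquad\varepsilon=1-\varphi(X).$$

\begin{proposition}\label{phi}
{\rm(i)} $\Tr\varphi_{V\otimes W}=\Tr\varphi_V\Tr\varphi_W$.

{\rm(ii)} $0\leq1-\varphi_{X^j}\leq j^2\varepsilon$ and $\|T_j\|\leq2\varepsilon$.

{\rm(iii)} $\F^j(\varphi_{X^{2j}})\geq0$.

{\rm(iv)} $\|\F(T_3)\|\leq\max\|\F(T_2)\|$, the maximum being over the two shadings.

{\rm(v)} There is a probability measure $\mu$ on $[-\delta,\delta]$ with $\int x^jd\mu=\overline{\Tr}(\varphi_{X^j}^2)$ for all $j$.
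\end{proposition}

Proof. Part (i) holds because $\varphi d$ respects the fusion rules.

For the rest we use the regular module. Let $Z_\pm=\bigoplus Y\otimes\bar Y$, summed over the simple $Y$ with left shading $\pm$ and right shading $+$. The pair $Z=(Z_+,Z_-)$ has a canonical unitary half-braiding $\gamma_W:W\otimes Z\to Z\otimes W$, so a $Z$-string may cross any diagram. For any such pair, encircling by a $W$-string is a $*$-representation of the fusion rules on $\Hom(1,Z_+)\oplus\Hom(1,Z_-)$, in which $W$ has norm at most $d(W)$. For our $Z$ this is left multiplication on the span of the $Y$'s (\cite{Mu}, \cite{NY1}, \cite{NY2}).

Let $\xi_\pm\in\Hom(1,Z_\pm)$ be the unit vector obtained by normalising $\sum\varphi(Y)d(Y)\,Y$. By Frobenius reciprocity a simple $W$ takes $\xi$ to $\varphi(W)d(W)\xi$, with the appropriate shadings. (The two normalising constants agree because the operators $X$ and $\bar X$ are adjoint.) Hence
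\begin{equation}\label{rule}
(\xi^*\otimes1)\gamma_W(1\otimes\xi)=\varphi_W.
\end{equation}
In pictures, joining $\xi$ to $\xi^*$ by a $Z$-string which crosses the strings $W$ is the same as inserting $\varphi_W$ on them.

(ii) Let $\Omega_i:X^j\to Z\otimes X^j$ be the isometry which inserts $\xi$ after the $i$th string and carries it to the left. By (\ref{rule}), $\Omega_i^*\Omega_l=\varphi_{[i+1,l]}$ for $i\leq l$. So $b_i=\Omega_i-\Omega_{i-1}$ has $b_i^*b_i=2\varepsilon$. Now use $T_j=b_1^*b_j$ and $2(1-\varphi_{X^j})=(\sum b_i)^*(\sum b_i)$.

(iii) Take $j$ nested caps with $\xi$ inside the innermost one, and carry the $Z$-string out through the top. This is a morphism $g:X^{2j}\to Z$, and $g^*g=\F^j(\varphi_{X^{2j}})$ by (\ref{rule}).

(iv) Let $\beta:X^2\to Z$ be a cap with $\xi$ inside, minus a cap with $\xi$ outside. Let $\beta'$ be the same with the other shading. Expanding and using (\ref{rule}) gives
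$$\beta^*\beta=-\F(T_2),\qquad(\beta^*\otimes1)\gamma_X(1\otimes\beta')=-\F^{\pm1}(T_3).$$
Since $T_3$ is self-adjoint, $\F(T_3)$ and $\F^{-1}(T_3)$ are adjoint and have the same norm.

(v) Formula (\ref{rule}) holds for $Z\otimes Z$ and $\xi\otimes\xi$ with $\varphi^2$ in place of $\varphi$. Let $\mu$ be the spectral measure of $X+\bar X$ at the vector $2^{-1/2}(\xi_+\otimes\xi_+\oplus\xi_-\otimes\xi_-)$. $\square$

\section{The limit planar algebra.}

From now on suppose that theorem \ref{maximal} is false. By lemma \ref{dense} there is a least limit point $s\in(4,9)$ of indices of maximal finite depth subfactors. Choose maximal finite depth planar algebras $P^k$ whose indices $s_k\to s$ satisfy the conclusion of that lemma. Fix a free ultrafilter. Limits, and the words ``most $k$'', will refer to it.

The dimension of $P^k_j$ is at most $9^j$ and nonzero projections have trace at least $1$. So the limits of the spaces $P^k_j$ form an irreducible subfactor planar algebra $P$ of index $s$. Each simple object of $P$ is a limit of simple objects of the $P^k$, and each fusion rule of $P$ holds in $P^k$ for most $k$. The integers $n$ and $m$ now refer to $P$. We shall rule out every value of $n$.

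By lemma \ref{dense} we can choose automorphisms $\sigma_k$ with $\sigma_k(s_k)\neq s_k$ and $\sigma_k(s_k)\to s$. Then $\varepsilon_k>0$ and $\varepsilon_k\to0$. Define
$$\psi=\lim\,(1-\varphi_k)/\varepsilon_k.$$
By \ref{phi}(ii) this is a finite non-negative function on the simple objects of $P$. It has $\psi(1)=0$, $\psi(X)=1$ and $\psi(\bar Y)=\psi(Y)$. We use the notation $\psi_W$ and $\psi_{[a,b]}$ as for $\varphi$, and put
$$t_j=\lim T_j/2\varepsilon_k={\textstyle\frac12}\left(\psi_{[1,j]}-\psi_{[1,j-1]}-\psi_{[2,j]}+\psi_{[2,j-1]}\right).$$

\begin{proposition}\label{psi}
{\rm(i)} $\tr\psi_{V\otimes W}=\tr\psi_V+\tr\psi_W$.

{\rm(ii)} $\|t_j\|\leq1$.

{\rm(iii)} $f_{2j}\F^j(\psi_{X^{2j}})f_{2j}\leq0$.

{\rm(iv)} If $n\geq3$ then $\|\F(t_3)\|\leq\delta/(s-1)$.

{\rm(v)} There is a positive measure $\nu$ on $[-\delta,\delta]$ such that
$$a_j:=\overline{\tr}(t_{j+2}^2)=\int(x/\delta)^jd\nu\qquad(j\geq0).$$
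\end{proposition}

Proof. The first four parts follow from \ref{phi}. For (iii) note that $f_{2j}\F^j(1)f_{2j}=0$. For (iv) note that (i) forces $t_2=(1-\delta E_1)/(s-1)$, so that $\F(t_2)=-\delta f_2/(s-1)$.

For (v), let $t_{ab}$ be $t_{b-a+1}$ placed on the strings $a,\dots,b$. Then $\psi_{X^j}=j+2\sum_{a<b}t_{ab}$. By (i) the partial trace of $t_{ab}$ over either of its end strings vanishes. So the $t_{ab}$ are mutually orthogonal and have trace zero. The variances $V_j=\overline{\tr}((\psi_{X^j}-j)^2)$ therefore satisfy
\begin{equation}\label{second}
V_{j+2}-2V_{j+1}+V_j=4a_j.
\end{equation}
On the other hand put $\lambda_k=\varphi_k(X)^2$. By \ref{phi}(i) and (v),
$$\int(x/\delta_k)^jd\mu_k=\lambda_k^j+\varepsilon_k^2(V_j+o(1)).$$
So we may take $\nu=\lim\,(x/\delta_k-\lambda_k)^2\mu_k/4\varepsilon_k^2$. $\square$

\vskip5pt

By (i) the mean value of $\psi$ on $f_j$ is $\psi_j=\delta U_j'(\delta)/U_j(\delta)$. Explicitly
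$$\psi_2=\frac{2s}{s-1},\quad\psi_3=1+\frac{2s}{s-2},\quad\psi_4=\frac{4s^2-6s}{[5]},\quad\psi_5=1+\frac{2s}{s-1}+\frac{2s}{s-3}.$$
The sequence $\psi_j$ is increasing and convex, because $y\coth y$ is.

A superscript $0$ will denote the value a quantity takes in $TL$ when $\psi(f_j)=\psi_j$. From the decompositions $X^2=1+f_2$, $X^3=2X+f_3$ and $X^4=2+3f_2+f_4$ we get
$$V^0_2=\frac4{s-1},\qquad V^0_3=\frac8{s-2},\qquad V^0_4=\frac{12}{s-1}+\frac{20}{[5]}.$$
So by (\ref{second}),
\begin{equation}\label{TLvalues}
a_0^0=\frac1{s-1},\qquad a_1^0=\frac2{(s-1)(s-2)},\qquad a_2^0=\frac{1+5/[5]}{(s-1)(s-2)}.
\end{equation}
Of course $a_j=a_j^0$ for $j\leq n-3$. We write $\nu^0$ for the linear functional on polynomials with $\nu^0(x^j)=\delta^ja_j^0$. Observe that
\begin{equation}\label{positive}
\nu^0(U_j)\geq0,
\end{equation}
since $s\,\nu^0(U_j)$ is the trace of $(t^0_{j+2})^2$ on $X\otimes f_j\otimes X$.

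The next lemma is the only place where we use the minimality of $s$.

\begin{lemma}\label{small}
If $Y$ is a simple object of $P$ with $\psi(Y)>0$, then $d(Y)=2$ or $d(Y)\geq\min(\delta,\sqrt8)$. The first case does not occur for a summand of $X^2$.
\end{lemma}

Proof. Write $Y=\lim Y_k$. We have $\varphi_k(Y_k)\to1$, and $\varphi_k(Y_k)\neq1$ for most $k$. An algebraic number has only finitely many conjugates, so $d(Y_k)\neq d(Y)$ for most $k$. Thus $d(Y)^2$ is a limit point of the indices $d(Y_k)^2$ of irreducible finite depth subfactors.

Suppose $d(Y)^2<s$. Factor each of these subfactors into at most three maximal ones, which have finite depth by \cite{Bi}. The index of some factor is not constant in $k$, and by the choice of $s$ it tends to $4$. The remaining indices have product less than $9/4$, so this product is $1$ or $2$. Hence $d(Y)^2$ is $4$ or $8$.

Now suppose $Y\subseteq X\otimes\bar X$ and $d(Y)=2$. By lemma \ref{dense}, $d(Y_k)=2\cos(\pi/\ell_k)$ with $\ell_k\to\infty$. Form the bipartite graph of left multiplication by $Y_k$ on the simple objects of the same type as $X$. It has an edge joining the two copies of $X$, and $d$ is a positive eigenvector with eigenvalue $d(Y_k)$. For most $k$ the component of this edge is therefore a Coxeter graph of type $A$ or $D$ with Coxeter number $\ell_k$ (\cite{GHJ}). In these graphs only the middle edge of an $A$ graph can join vertices of equal weight. That weight is about $\ell_k/\pi$ times the weight of an end vertex, which is at least $1$. This contradicts $d(X)<3$. $\square$

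\section{The case $n\geq4$.}

The first step needs a conjugate at a definite distance from $s$, so it does not use $\psi$.

\begin{proposition}\label{infinite}
$n\neq\infty$.
\end{proposition}

Proof. Suppose $P=TL$. The integer $n_k$ belonging to $P^k$ is finite, as $P^k$ has finite depth and index greater than $4$, and $n_k\to\infty$. By lemma \ref{dense} we can choose new automorphisms so that $\varphi_k(X)\delta_k=u_k+u_k^{-1}$, where $u_k$ has a limit strictly between $\sqrt q$ and $q$. We work in $P^k$ and drop the index $k$. All constants will be uniform in $k$.

Put $v=u^2/q>1$ and $y=v+v^{-1}$. The mean of $\varphi$ on $f_j$ is $\varphi_j=U_j(u+u^{-1})/[j+1]$, and direct expansion gives a constant $C$ with
\begin{equation}\label{expand}
[j+1]\varphi_j^2=CU_j(y)+O(v^{-j}).
\end{equation}
Let $L(p)=\int p\,d\mu-Cp(y)$. For $j<n$ the left side of (\ref{expand}) is $\int U_jd\mu$. So $L$ is bounded on those polynomials of degree less than $n$ whose coefficients in the basis $U_j$ are bounded.

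Let $p=(x-y)^2U_i^2$ with $i=\lfloor(n-3)/2\rfloor$. It is such a polynomial, because $U_i^2=U_0+U_2+\dots+U_{2i}$. Hence $\int p\,d\mu=L(p)=O(1)$. Let $g=x^e+2yx^{e-1}$, where $e=n-1-2i\in\{2,3\}$. Then $U_{n+1}-gp$ is also such a polynomial. Since $p\geq0$ and $g$ is bounded on $[-\delta,\delta]$,
$$L(U_{n+1})=\int gp\,d\mu+L(U_{n+1}-gp)=O(1).$$
Together with (\ref{expand}) this says
$$\overline{\Tr}\left((\varphi_{f_{n+1}}-\varphi_{n+1})^2\right)=\int U_{n+1}d\mu-[n+2]\varphi_{n+1}^2=O(1).$$
But $f_{n+1}$ contains $f_{n-1}$. So the left side is at least $[n](\varphi_{n-1}-\varphi_{n+1})^2$, which grows like $v^n$. $\square$

\vskip5pt

For finite $n$ we use the same idea with exact constants. Let $\Lambda$ be the linear functional on polynomials with $\Lambda(U_j)=\overline{\Tr}(\psi_{f_j}^2)$. Equation (\ref{second}) reads
$$4s\,\nu(p)=\Lambda((x-\delta)^2p)-2s\,p(\delta).$$
The functionals $\Lambda$ and $\Lambda^0$ agree in degrees less than $n$. If $p=x^{n-1}+2\delta x^{n-2}+\cdots$, then $(x-\delta)^2p-U_{n+1}$ has degree less than $n$. So by facts \ref{first} and \ref{variance},
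\begin{equation}\label{jump}
4s\,(\nu-\nu^0)(p)=\overline{\Tr}\left((\psi_{f_{n+1}}-\psi_{n+1})^2\right)\geq[n]J_n,
\end{equation}
where
$$J_n=\frac{(\psi_{n+1}-\psi_{n-1})^2}{1-[n]/[n+2]}.$$
The sequence $J_n$ is increasing, and
$$J_4=\frac{4s^2(s^2-4s+5)^2}{(s-1)(s-2)^2(s-3)(s^2-5s+5)}.$$

\begin{proposition}\label{five}
$n\leq4$.
\end{proposition}

Proof. Suppose $n\geq5$ and take $p=x^2(U_{n-3}+2\delta U_{n-4})$ in (\ref{jump}). By (\ref{positive}), $\nu^0(p)\geq0$. Since $|U_j|\leq[j+1]$ on $[-\delta,\delta]$ and $a_2=a_2^0$, we have
$$\nu(p)\leq s\,a_2^0\,([n-2]+2\delta[n-3]).$$
Put $w=q^{-2}$. Then $[n-2]+2\delta[n-3]\leq w(3+2w)[n]$. Also $a_2^0\leq1/((s-1)(s-3))$, since $[5]-5(s-3)=(s-4)^2$. So (\ref{jump}) gives
$$\frac{(s^2-4s+5)^2}{(s-2)^2(s^2-5s+5)}\leq w(3+2w).$$
Substituting $s-2=w+w^{-1}$, the left side is at least
$$\frac{1+4w^2+w^4}{1-w+w^2-w^3+w^4}\geq\frac{1+4w^2+w^4}{1-w+w^2}.$$
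Hence $1-3w+5w^2-w^3-w^4\leq0$. But for $0<w<1$ this polynomial exceeds $1-3w+3w^2$, which is positive. $\square$

\begin{proposition}\label{four}
$n\neq4$.
\end{proposition}

Proof. Suppose $n=4$. Then (\ref{jump}) says
\begin{equation}\label{jump4}
(a_3-a_3^0)+2(a_2-a_2^0)\geq\frac{(s-2)J_4}{4s^2}.
\end{equation}
We bound the two terms on the left.

The polynomial $1+3y-4y^3=(1-y)(1+2y)^2$ is non-negative on $[-1,1]$, so $a_3\leq(a_0+3a_1)/4$. By (\ref{positive}) with $j=3$ we have $a_3^0\geq2a_1^0/s$. Using (\ref{TLvalues}),
$$(s-1)(a_3-a_3^0)\leq\frac14+\frac2s-\frac1{2(s-2)}.$$

For the other term write $\psi_{X^4}=\psi^0_{X^4}+2\tau$, where $\tau\in\End(f_4)$ has trace zero. Then $a_2-a_2^0=\overline{\Tr}(\tau^2)/s^2$. We have $\psi^0_{X^4}=\psi_4f_4+\psi_2(1-f_4-z)$, where $z$ is the projection onto the trivial isotypic part. The coefficient of $E_2E_1E_3E_2$ in $z$ is $1/(s-1)$. By fact \ref{coeff} its coefficient in $\psi^0_{X^4}$ is
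$$\frac{\psi_4-\psi_2}{(s-1)(s-2)}-\frac{\psi_2}{s-1}=-2b,\qquad\hbox{where }b=\frac{s(s-4)}{(s-2)[5]}.$$
So \ref{psi}(iii) says that $bf_4-\F^2(\tau)\geq0$. This operator has trace $b[5]$. Every summand of $f_4$ has dimension at least $s-2$, so its norm is at most $b[5]/(s-2)$. Hence $b^2[5]+\Tr(\tau^2)\leq b^2[5]^2/(s-2)$, that is,
$$a_2-a_2^0\leq\frac{(s-4)^2}{(s-2)^3}\cdot\frac{(s-1)(s-3)}{[5]}\leq\frac2{27}\cdot\frac{48}{55}<0.065.$$
Here the first factor is largest at $s=8$ and the second at $s=9$.

Multiplying (\ref{jump4}) by $s-1$ we obtain
$$\left(1+\frac{s-1}{(s-2)(s-3)}\right)\left(1+\frac s{s^2-5s+5}\right)\leq\frac14+\frac2s-\frac1{2(s-2)}+0.13\,(s-1).$$
On $[4,9]$ the left side decreases and the right side increases. At $s=9$ they are $1.451\ldots$ and $1.440\ldots$, a contradiction. $\square$

\section{The case $n=3$.}\label{three}

We begin with some notation which will also serve for $n=2$. Suppose $m=1$. Then $f_n$ is a sum of two simple objects, whose dimensions have ratio $r\geq1$. Let $R\in\End(f_n)$ be $\sqrt r$ on the smaller one and $-1/\sqrt r$ on the larger one. Then
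$$\Tr R=0,\qquad R^2=f_n+\kappa R,\qquad\kappa=\sqrt r-1/\sqrt r.$$
Let $R'$ be a self-adjoint element of trace zero in $\End(f_n)$ for the other shading, with $R'^2=f_n+\kappa'R'$.

Consider the Hilbert space $\HH=\Hom(f_{n-1},X^{n+1})$. Bending the bottom right string of $f_n$ and of $R$ up to the top gives vectors $v_1$ and $w$ in $\HH$. We scale the inner product so that they are orthonormal. Bending the bottom left string of $f_n$ and of $R'$, for the other shading, gives orthonormal vectors $v_2$ and $w'$. The vectors $v_1,v_2$ lie in the Temperley--Lieb part $\HH^0$ of $\HH$, and $\HH=\HH^0\oplus\mathbb Cw$.

The two bendings differ by $\F$. So by fact \ref{coeff}
\begin{equation}\label{angle}
\langle v_1,v_2\rangle=(-1)^{n-1}/[n],
\end{equation}
and $w'=\lambda w$, where $\F^{\pm1}(R')=\lambda R$. The operator $R_1=R\otimes1$ acts on $\HH$ by
$$v_1\mapsto w,\qquad w\mapsto v_1+\kappa w,$$
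and is zero on the orthogonal complement of these two vectors. The operator $R_2=1\otimes R'$ acts in the same way on $v_2$ and $w'$, with $\kappa'$ in place of $\kappa$.

\begin{lemma}
If $n=3$ then $m=1$.
\end{lemma}

Proof. Let $y=\psi_{[1,4]}-\psi_{[1,2]}-\psi_{[3,4]}=2(t_{13}+t_{14}+t_{23}+t_{24})$, and put $D=s-1$. By \ref{psi}(v),
$$\overline{\Tr}(y^2)=4s^2(a_0+2a_1+a_2)\leq16s^2a_0=4D\psi_2^2.$$
If $m\geq2$ then $f_2\otimes f_2=1+f_2+f_4$ contains three copies of $f_2$. The operator $y$ has trace zero on $f_2\otimes f_2$. It equals $-2\psi_2$ on the trivial summand and $-\psi_2$ on each copy of $f_2$. So the complement of these four summands is nonzero, and
$$\Tr(y^2)\geq\psi_2^2\left(4+3D+\frac{(2+3D)^2}{D^2-1-3D}\right)>(13+3D)\psi_2^2.$$
This forces $D>13$. $\square$

\begin{proposition}\label{notthree}
$n\neq3$.
\end{proposition}

Proof. Suppose $n=3$. We have $\rho(R)=\omega R$ with $\omega^3=1$. Conjugation of objects interchanges the two shadings of $f_3$, so we take $R'=\F^3(R)$. Then $\kappa'=\kappa$ and $\lambda=\omega^{\pm1}$. There is a real number $\alpha$ such that $\psi_{f_3}$ is $\psi_3+2\alpha R$ for one shading and $\psi_3+2\alpha R'$ for the other.

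We first bound $r$ from above. Let $p$ be the smaller summand of $f_3$, so that $d(p)=[4]/(1+r)$, and let $p'$ be its conjugate. The partial trace of $p'$ is $d(p)f_2/[3]$, so
$$\Tr((p\otimes1)(1\otimes p'))=d(p)^2/[3].$$
On $\HH$ these two projections have rank one. Their ranges are spanned by $v_1+\sqrt r\,w$ and $v_2+\sqrt r\,w'$. So the $f_2$-isotypic part of $X^4$ contributes $[3]\,|1/[3]+r\omega|^2/(1+r)^2$ to the trace. The other isotypic parts make non-negative contributions. Hence
\begin{equation}\label{triple}
|1+[3]r\omega|\leq[4].
\end{equation}
Since $\delta<3$, this gives
$$r\leq\delta-\frac1{\delta+1}<\frac{11}4\quad\hbox{in all cases},\qquad r\leq\delta-\frac1{\delta-1}<\frac52\quad\hbox{if }\omega=1.$$

Next we bound $a_2$ from below by splitting $t_4$ into blocks with respect to $f_4$ and $1-f_4$. The compression of $t_4$ to $1-f_4$ is the same as in $TL$, because $R_1$ and $R_2$ compress to zero there. Since $\psi_{[1,4]}=\psi_2$ on $\HH$, we have
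$$t_4w=(\psi_2-\psi_3-2\alpha\kappa)w-\alpha(v_1+\bar\lambda v_2).$$
By (\ref{angle}) the two off-diagonal blocks together contribute $4\alpha^2(s-1+{\rm Re}\,\omega)$ to $\Tr(t_4^2)$.

In $TL$ the $f_4$ block is the scalar $g=(\psi_4-2\psi_3+\psi_2)/2$. In $P$ this block has the same trace, since $\Tr t_4=0$. On the copy of $f_2$ given by $w$ it differs from $g$ by $-K$, where
$$K=h+2\alpha\kappa,\qquad h=\frac{\psi_4-\psi_2}2=\frac{s(s^2-2s+2)}{(s-1)[5]}.$$
All this holds for either shading. Now apply fact \ref{variance} to the $f_4$ block, and use $a_2\leq a_0$ and (\ref{TLvalues}). The result is
\begin{equation}\label{key}
\frac{[3][5]}{[5]-[3]}K^2+4(s-1+{\rm Re}\,\omega)\alpha^2\ \leq\ s^2(a_0-a_2^0)=\frac{s(s-4)}{s-2}\,h.
\end{equation}

Suppose $\omega=1$. Applying the Cauchy--Schwarz inequality to $h=K-2\kappa\alpha$, we deduce from (\ref{key}) that
$$\frac{\kappa^2}s\geq\frac{(s-2)h}{s(s-4)}-\frac{[5]-[3]}{[3][5]}=\frac4{(s-1)(s-4)}.$$
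So $\kappa^2>9/10$. But $r<5/2$ gives $\kappa^2=r+r^{-1}-2<9/10$.

Suppose instead that ${\rm Re}\,\omega=-1/2$, and put $\theta=-\alpha\sqrt r$. By fact \ref{coeff},
$$f_3\F(t_3)f_3=af_3+\alpha\omega^{\pm1}R',\qquad a=\frac{\psi_3-1}{2[3]}=\frac s{(s-1)(s-2)}.$$
Evaluate this on $p'$. By \ref{psi}(iv) we get $a^2+a\theta+\theta^2\leq s/(s-1)^2$, that is,
$$\theta^2+a\theta\leq a(s-4)/(s-2).$$
If $\theta\geq2/7$ this gives $s(4s^2-55s+200)\leq16$, which is false because the quadratic factor always exceeds $10$. So $\theta<2/7$, and
$$K=h-2\theta(1-1/r)>h-4/11.$$
Now (\ref{key}) implies
$$\frac{(h-4/11)^2}h\cdot\frac{(s-1)(s-2)}{s(s-4)}\cdot\frac{[5]}{[5]-[3]}\leq1.$$
Each of the three factors decreases with $s$, as does $h$. At $s=9$ we have $h=117/88$, and the product is
$$\frac{7225}{10296}\cdot\frac{56}{45}\cdot\frac{55}{47}>1.02.$$
This is a contradiction. $\square$

\begin{remark}
{\rm For $SU(3)$ we have $s=9$, $\omega=1$ and $r=15/6$, and $\psi$ is the Casimir operator. Then (\ref{triple}) and (\ref{key}) are both equalities.}
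\end{remark}

\section{The case $n=2$.}\label{two}

This is the only case in which we use the maximality of the $P^k$.

\begin{lemma}\label{twosummands}
If $n=2$ then, for each shading, $f_2$ is the sum of two non-isomorphic self-conjugate simple objects, each of dimension at least $\min(\delta,\sqrt8)$.
\end{lemma}

Proof. By \ref{psi}(i) and the positivity of $\psi$, if $\psi$ vanishes on two objects then it vanishes on their tensor product. So the summands of $X\otimes\bar X$ on which $\psi=0$ form a subalgebra, in $P$ and in most $P^k$. It is not everything, since $\psi$ has mean $2$. Subalgebras correspond to intermediate subfactors (\cite{Bi}), so this one is trivial. By lemma \ref{small} every summand of $f_2$ therefore has dimension at least $\min(\delta,\sqrt8)$. Three times this number exceeds $s-1$, so $f_2$ has exactly two summands. The same holds for the other shading.

Suppose the two summands are isomorphic or conjugate to each other. In the first case $\dim P_2=5$, and in the second $\rho=-1$ on the orthogonal complement of $TL_2$. So the same thing happens for the other shading. Then $\psi=\psi_2$ on $f_2$ for both shadings. On a vector in $\Hom(X,X^3)$ killed by caps, $t_3$ then acts as $1-\psi_2<-1$. This contradicts \ref{psi}(ii). $\square$

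\begin{proposition}\label{nottwo}
$n\neq2$.
\end{proposition}

Proof. Suppose $n=2$. By the lemma $m=1$ and $\rho(R)=R$. So we may take $R'=\F(R)$, and then $w'=w$. Choose the shading for which $r$ is larger, so that $|\kappa'|\leq\kappa$. Write $f_2=Y_1+Y_2$ with $d_1=d(Y_1)=(s-1)/(1+r)$. There are real numbers $\alpha,\alpha'$ such that $\psi_{f_2}$ is $\psi_2+2\alpha R$ and $\psi_2+2\alpha'R'$ for the two shadings. Then
$$t_3w=-(\psi_2-1+\alpha\kappa+\alpha'\kappa')w-\alpha v_1-\alpha'v_2.$$
By \ref{psi}(ii) and (\ref{angle}),
$$\left(\frac{s+1}{s-1}+\alpha\kappa+\alpha'\kappa'\right)^2+\alpha^2+\alpha'^2-\frac{2\alpha\alpha'}\delta\leq1.$$
Minimising the left side over $\alpha$ and $\alpha'$ gives
\begin{equation}\label{skew}
\kappa^2+\kappa'^2+\frac{2\kappa\kappa'}\delta\geq\frac4{s-1}>\frac12.
\end{equation}
Hence $\kappa^2\geq2\delta/((\delta+1)(s-1))>3/16$, so $r>3/2$.

If $s\leq8$ then $d_1\geq\delta$, and $r\leq\delta-\delta^{-1}-1<3/2$. So $s>8$ and $d_1\geq\sqrt8$, whence
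$$3/2<r<1.83,\qquad d_1^2-s<{\textstyle\frac4{25}}(s-1)^2-s<2.$$
The object $Y_1\otimes Y_1$ contains $Y_2$, for otherwise $1+Y_1$ would be a subalgebra of $X\otimes\bar X$ in most $P^k$. There are two cases.

(i) Suppose $Y_1\otimes Y_1$ contains $Y_1$. Then it contains $X\otimes\bar X$, so $d_1\geq\delta$. The complement of $X\otimes\bar X$ has dimension less than $2$, so $\psi$ vanishes on it by lemma \ref{small}. By \ref{psi}(i) we have $2d_1^2\psi(Y_1)=2s$, and therefore $\psi(Y_1)\leq1$.

On the other hand \ref{psi}(iii) and fact \ref{coeff} give $\alpha R'\leq\delta/(s-1)$. The negative eigenvalue of $R'$ has modulus at least $1/\sqrt r$, so $\alpha\geq-\delta\sqrt r/(s-1)$. Hence
$$\psi(Y_1)=\psi_2+2\alpha\sqrt r\geq\frac{2(s-\delta r)}{s-1}=\frac{2\delta}{\delta-1}-\frac{2\delta}{d_1}\geq\frac2{\delta-1}>1,$$
a contradiction.

(ii) Suppose $Y_1\otimes Y_1$ does not contain $Y_1$. The projection onto $Y_1$ is $p=(f_2+\sqrt rR)/(1+r)$. The number $\Tr(\F(p)^3)$ is the squared norm of the component $Y_1\otimes Y_1\to Y_1$ of the multiplication of $X\otimes\bar X$, so it is zero. Since $\F(f_2)=E_1-1/\delta$, this says
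$$\frac{s-2-3r}\delta+r^{3/2}\kappa'=0.$$
Thus $\kappa'<0$, and the left side of (\ref{skew}) is at most $(2-2/\delta)\kappa^2\leq4\kappa^2/3$. So $\kappa^2>3/8$ and $r>1.8$. But then
$$|\kappa'|<\frac{7-5.4}{2\cdot(1.8)^{3/2}}<\frac13,$$
while $r<1.83$ gives $\kappa^2<0.38$. Hence $\kappa^2+\kappa'^2<1/2$, contradicting (\ref{skew}). $\square$

\begin{remark}
{\rm For $SO(3)$ we have $s=9$, $r=5/3$ and $Y_1\cong X$. This is case (i), with equality throughout its last display.}
\end{remark}

\section{Proof of the main theorems.}

Propositions \ref{infinite}, \ref{five}, \ref{four}, \ref{notthree} and \ref{nottwo} leave no value for $n$. This proves theorem \ref{maximal}.

\vskip5pt

Proof of theorem \ref{main}. Fix $c<9$. By lemma \ref{dense} the set $\I$ is well ordered, so $4$ is not a limit from above. By theorem \ref{maximal}, maximal finite depth subfactors then have only finitely many indices in $[4,c]$.

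An irreducible finite depth subfactor with index in $(1,c]$ is a composite of at most three maximal ones. Each of these has finite depth, and its index is $2$ or at least $4\cos^2(\pi/5)>2.6$. Three factors can only give the index $8$. If there are two factors and both have index greater than $2$, then both have index less than $3.5$, and finitely many products arise. If one of two factors has index $2$, we get $8\cos^2(\pi/\ell)$ or one of finitely many other numbers.

For a reducible finite depth subfactor, $\delta$ is the sum of the dimensions of the two or more simple summands of $X$. Each of these dimensions lies between $1$ and $\sqrt c-1<2$, so again only finitely many values arise.

Finally, the three sequences in the introduction show that $4$, $8$ and $9$ are limit points of $\I$. $\square$

\vskip5pt

An object $Y$ of a unitary fusion category gives a finite depth subfactor of index $d(Y)^2$. So for any $c<3$ the dimensions $\leq c$ of such objects are, with finitely many exceptions, the numbers $2\cos(\pi/\ell)$ and $2\sqrt2\cos(\pi/\ell)$.

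Lemma \ref{dense} and proposition \ref{psi} are valid at every limit point of $\I$ above $4$, but our analysis of small $n$ is not. We do not know whether every limit point is accounted for by quantum groups at roots of unity, as the first three are.

\end{document}
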